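\documentclass[aps,prb,onecolumn,nofootinbib,amsmath,amssymb]{revtex4-2}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{The $k$-th neighbor Spectral Form Factor to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Spectral Form Factor (SFF) is a sum of contributions from pairs of levels that lie
$k$ steps apart. For random matrices, the available closed forms of these $k$-th neighbor
SFFs ($k$nSFFs) rest on Wigner-like surmises. We prove an asymptotic expansion of the bulk
$k$nSFF to all orders in $1/k$, for every Dyson index $\beta>0$ and every fixed time $t$,
before or after the Heisenberg time. Its leading term is
$A_\beta(t/2\pi)\,(2\pi k)^{-t^2/\beta\pi^2}\cos kt$, where $A_\beta$ is an explicit
product of Gamma functions. The envelope therefore decays as a power of $k$ and is not
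Gaussian in time.

We show that this power law is what makes the ramp linear. With $K$ neighbors included,
the ramp starts at the time $\pi(\beta\ln\ln K/\ln K)^{1/2}$ to leading order. Among $N$
levels, the deepest $k$nSFF is at $k^*\sim(2N\ln N/3\beta)^{1/3}$. The even and odd
neighbors have a diverging resonance at $t=\pi m$ exactly when $m^2\le\beta$, and we
compute its height. The proof also gives the complete Forrester--Haldane expansion of the
two-level correlation function, with all its amplitudes, for every $\beta>0$.
\end{abstract}

\maketitle

\section{Introduction}

The energy levels of a chaotic quantum system are expected to be correlated like the
eigenvalues of a random matrix \cite{BGS,Mehta}. In the time domain, these correlations
appear as the linear ramp of the Spectral Form Factor (SFF). Martinez-Azcona, Shir and
Chenu \cite{MSC} split the SFF into $k$-th neighbor SFFs ($k$nSFFs). Each is proportional
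to $f_t^{(k)}=\av{\cos ts^{(k)}}$, where $s^{(k)}$ is the $k$-th neighbor level spacing
($k$nLS). From a generalized Wigner surmise they obtained an approximation of $f_t^{(k)}$,
which reduces to $e^{-t^2/2\beta}\cos kt$ at large $k$. They used it to study the deepest
$k$nSFF, the onset of the ramp and a resonance of the even and odd neighbors, and they left
open why the $k$nSFFs add up to a \emph{linear} ramp. Their later surmise \cite{SMC} is
fitted to the logarithmic variance of $s^{(k)}$ \cite{FMP}, for which precise results are
given in \cite{TRK}. Neither surmise has a controlled error.

Most rigorous results concern the number $\mathcal N$ of levels in an interval. At
$\beta=2$ its generating function is a determinant, with Fisher--Hartwig asymptotics
\cite{BW,DIK} whose higher orders are studied in \cite{IAC}. For general $\beta$, Chhaibi,
M\'eliot, Najnudel and Nikeghbali \cite{CMNN} proved the predicted \cite{FF,FLD} leading
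behavior of $\av{e^{u\mathcal N}}$ on a fixed arc, for $u$ real or close to zero.
Nikeghbali \cite{Nik} obtained the leading term in the bulk for $|\im u|<\pi$, along with
the leading behavior of the $k$nLS density. This strip corresponds to $|t|<\pi$, so it
contains neither the resonance at $t=\pi$ nor the Heisenberg time $2\pi$. For the two-level
correlation function, Haldane and Forrester predicted an expansion with infinitely many
harmonics \cite{Haldane,Forrester}, known for $\beta=1$ and for even $\beta$. Building on
Qu and Valk\'o \cite{QV}, Assiotis \cite{Assiotis} proved its first term for all $\beta$
and listed the complete expansion as open.\footnote{Reference \cite{CMNN} announces an
unpublished manuscript on large-distance expansions of correlation functions, which we have
not seen.}

In this work we determine the $k$nSFF at large $k$ to all orders, for all $\beta>0$ and all
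fixed times. The first term is
\begin{equation}\label{intro}
 f_t^{(k)}=(2\pi k)^{-t^2/\beta\pi^2}
 \Big[A_\beta\Big(\frac t{2\pi}\Big)\cos kt+O\Big(\frac{\ln k}{k}\Big)\Big],
\end{equation}
with $A_\beta$ given in Eq.~\eqref{A}. The error stays small compared with the power of
$k$, however large the exponent is. This requires the $k$nLS density up to errors smaller
than any power of $k$, which leading-order limit theorems do not provide.

Section \ref{sec:rmt} collects the known results that we use. We derive the expansion in
Sec.~\ref{sec:main} and locate the minima of the $k$nSFFs in Sec.~\ref{sec:prop}.
Section \ref{sec:build} sums them and treats the ramp, its onset and the resonances.
Section \ref{sec:disc} concludes. Three steps of the proof are in the Appendices: the
expansion of a single mode (App.~\ref{app:modes}), a bound on the high modes
(App.~\ref{app:tail}) and the value of the amplitude (App.~\ref{app:amp}).

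\section{Random matrix ensembles in the bulk}\label{sec:rmt}

In the bulk of the spectrum, the Gaussian ensemble of index $\beta$ converges to the
$\mathrm{Sine}_\beta$ process \cite{VV}, and so does the circular ensemble
\cite{KS,Nakano}. The GOE, GUE and GSE are $\beta=1,2,4$. We work in this limit, at unit
mean spacing. The $k$nLS $s^{(k)}$ is the distance from a typical level to its $k$-th
neighbor on the right, and $\mathcal P^{(k)}(s)$ is its density. ``Typical'' refers to the
Palm measure, under which consecutive spacings are stationary and $\av{s^{(k)}}=k$
\cite{DVJ}. Throughout,
\begin{equation}
 g=\frac2\beta,\qquad \lambda=2\pi s,\qquad L=2\pi k,\qquad x=\frac t{2\pi},\qquad
 \eta=2gx^2=\frac{t^2}{\beta\pi^2}.
\end{equation}
Constants may depend on $\beta$, and $\sim$ means that a ratio tends to one.

First, we recall how the levels around a typical level are generated by a random phase
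\cite{LV,VVPalm}, in the form given in Sec.~2 of \cite{QV}. Let $Z$ be a complex Brownian
motion with independent standard real and imaginary parts, and let
\begin{equation}\label{sde}
 d\varphi_\lambda(u)=\lambda\tfrac\beta4e^{\beta u/4}du
 -\tfrac\beta2\sin\varphi_\lambda(u)\,du+\re\big[(e^{-i\varphi_\lambda(u)}-1)dZ\big],
 \qquad \varphi_\lambda(-\infty)=0 .
\end{equation}
The phase $\varphi_\lambda\equiv\varphi_\lambda(0)$ is continuous and strictly increasing
in $\lambda$, with $\varphi_0=0$. For $\lambda=e^{\beta u/4}$ it has the law of
$\varphi_1(u)$. Let $\Theta\in[0,2\pi]$ be independent of $Z$, with density
$h(\theta)\propto|\sin(\theta/2)|^\beta$. Then $2\pi s^{(k)}$ is distributed as the
solution $\lambda$ of
\begin{equation}\label{shoot}
 \varphi_\lambda+\Theta=2\pi k .
\end{equation}
Here we used that $\Theta$ and $2\pi-\Theta$ have the same law.

Second, we define
\begin{equation}\label{A}
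 A_\beta(x)=\lim_{n\to\infty}n^{2gx^2}\prod_{j=1}^n
 \left[\frac{\Gamma(1+j\beta/2)^2}{\Gamma(1+j\beta/2+x)\,\Gamma(1+j\beta/2-x)}\right]^2 .
\end{equation}
Each bracket equals $1-gx^2/j+O(j^{-2})$, so $A_\beta$ is an even entire function with
$A_\beta(0)=1$. Let $\mathcal N_n(\theta)$ be the number of eigenvalues of the circular
ensemble of size $n$ in an arc of length $\theta$. The fixed-arc theorem of
\cite[Sec.~11.4]{CMNN} states, in our notation, that for fixed $0<\theta<2\pi$ and real $a$,
\begin{equation}\label{FH}
 \lim_{n\to\infty}\big(2n\sin\tfrac\theta2\big)^{-2ga^2}
 \big\langle e^{a[2\pi\mathcal N_n(\theta)-n\theta]}\big\rangle
 =\Big(\frac{\sinh\pi a}{\pi a}\Big)^2A_\beta(ia).
\end{equation}
The prefactor on the right is the factor $j=0$ of the product in \eqref{A}. We need
\eqref{FH} only for small $a<0$, and only to identify an amplitude.

\section{Long-range contributions to the SFF}\label{sec:main}

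Take $N$ consecutive levels $E_1<\dots<E_N$, starting from a typical one. By stationarity
of the spacings, the decomposition of \cite{MSC} is exact:
\begin{equation}\label{dec}
 S_t=\frac1{N^2}\Big\langle\Big|\sum_{j=1}^Ne^{-itE_j}\Big|^2\Big\rangle
 =\frac1N+\sum_{k=1}^{N-1}S_t^{(k)},\qquad
 S_t^{(k)}=\frac{2(N-k)}{N^2}f_t^{(k)} .
\end{equation}
We study $F_t^{(k)}=\av{e^{its^{(k)}}}$ for complex $t$. For real $t$,
$f_t^{(k)}=\re F_t^{(k)}$.

\subsection{An exact equation for all spectral distances}

It\^o's formula applied to \eqref{sde} gives, for a test function $G$,
\begin{equation}\label{ito}
 \frac d{d\lambda}\av{G(\varphi_\lambda)}=\av{G'(\varphi_\lambda)}
 +\frac2\lambda\big\langle g(1-\cos\varphi_\lambda)G''(\varphi_\lambda)
 -\sin\varphi_\lambda\,G'(\varphi_\lambda)\big\rangle .
\end{equation}
Choose $G(\varphi)=\Pr(\varphi+\Theta\ge2\pi k)$. Then $G'=h$ on $[2\pi(k-1),2\pi k]$,
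with $h$ extended periodically, and $G'=0$ elsewhere. Since $G'$ is bounded and absolutely
continuous, the It\^o--Tanaka formula justifies \eqref{ito}. The last term vanishes because
$g(1-\cos\varphi)h'=h\sin\varphi$. By \eqref{shoot}, the density
$p_k(\lambda)=\mathcal P^{(k)}(s)/2\pi$ of $2\pi s^{(k)}$ is thus
\begin{equation}\label{pk}
 p_k(\lambda)=\big\langle h(\varphi_\lambda)\,
 \mathbf 1\{2\pi(k-1)<\varphi_\lambda<2\pi k\}\big\rangle .
\end{equation}
This is also the density of $\varphi_\lambda+\Theta$ at the point $2\pi k$. Its sum over
$k$ is the pair correlation formula of \cite{QV}; see also \cite{LQVV}.

Equation \eqref{pk} implies $p_k(\lambda)\le\|h\|_\infty\Pr(2\pi s^{(k-1)}\le\lambda)$,
with $s^{(0)}=0$. By induction,
$\Pr(\varphi_\lambda+\Theta\ge2\pi k)\le(\|h\|_\infty\lambda)^k/k!$. All exponential
moments of $\varphi_\lambda$ are therefore finite, and \eqref{ito} holds for
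$G=e^{iy\varphi}$ with any complex $y$. For real $a$ with $|a|\le\sigma$, Gronwall's
inequality gives
\begin{equation}\label{expmom}
 \av{e^{a(\varphi_\lambda-\lambda)}}\le C_\sigma\lambda^D\quad(\lambda\ge1),
 \qquad D=4g\sigma^2+2\sigma .
\end{equation}
Markov's inequality and \eqref{shoot} then give, for every $\sigma>0$ and $\xi\ge0$,
\begin{equation}\label{tails}
 \Pr\big(|2\pi s^{(k)}-L|>\xi\big)\le C_\sigma'(L+\xi)^De^{-\sigma\xi}.
\end{equation}

We now introduce the modes
\begin{equation}
 Q_y(\lambda)=\av{e^{iy(\varphi_\lambda+\Theta)}}=H_y\av{e^{iy\varphi_\lambda}},\qquad
 H_y=\av{e^{iy\Theta}}
 =\frac{e^{i\pi y}\,\Gamma(1+\beta/2)^2}{\Gamma(1+\beta/2+y)\Gamma(1+\beta/2-y)} .
\end{equation}
The reflection and Stirling formulas, together with \eqref{expmom}, show that
\begin{equation}\label{apriori}
 |e^{-iy\lambda}Q_y(\lambda)|\le C\lambda^D(1+|y|)^{-1-\beta}
 \qquad(|\im y|\le\sigma,\ \lambda\ge1).
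\end{equation}
Insert $G=e^{iy\varphi}$ in \eqref{ito} and use $(y-\beta/2)H_y=(y+1+\beta/2)H_{y+1}$. This
yields
\begin{equation}\label{ode}
 \lambda Q_y'=i\lambda yQ_y+(\mathcal LQ)_y,\qquad
 (\mathcal LQ)_y=c_y^+(Q_{y+1}-Q_y)+c_y^-(Q_{y-1}-Q_y),
\end{equation}
where $c_y^\pm=gy^2\pm(g+1)y$. For integer $y$ this is the hierarchy of \cite{QV}, up to
the factor $H_y$. Non-integer $y$ are needed to tell the neighbors apart. Indeed, Poisson
summation of \eqref{pk} gives, for every complex $\omega$,
\begin{equation}\label{poisson}
 \sum_{k\ge1}e^{2\pi i\omega k}\,\mathcal P^{(k)}(s)=\sum_{y\in\omega+\mathbb Z}Q_y(\lambda).
\end{equation}
To justify it, expand the continuous periodic function
$\varphi\mapsto h(\varphi)e^{i\omega(2\pi\lceil\varphi/2\pi\rceil-\varphi)}$ in its
absolutely convergent Fourier series $(2\pi)^{-1}\sum_mH_{\omega+m}e^{im\varphi}$, multiply
by $e^{i\omega\varphi}$, and average at $\varphi=\varphi_\lambda$.

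\subsection{The $k$nLS distributions at large distance}

Equation \eqref{ode} has formal solutions
$Q_{\nu+m}=e^{i\nu\lambda}\lambda^{-2g\nu^2}\sum_{n\ge0}u_{n,m}(\nu)\lambda^{-n}$,
$m\in\mathbb Z$, with $u_{0,m}=\delta_{m0}$. Matching powers of $\lambda$ gives
\begin{equation}\label{rec}
 im\,u_{n+1,m}=[2gm(2\nu+m)-n]\,u_{n,m}-c^-_{\nu+m}u_{n,m-1}-c^+_{\nu+m}u_{n,m+1}.
\end{equation}
The equations with $m\ne0$ determine $u_{n+1,m}$. The equation with $m=0$ at the next
order then determines $u_{n+1,0}$. Only divisions by nonzero integers occur, so each
$u_{n,m}$ is a polynomial in $\nu$, and it vanishes for $|m|>n$. We set
$b_n(\nu)=\sum_mu_{n,m}(\nu)$. At first order $u_{1,\pm1}=\pm ic^\mp_{\nu\pm1}$ and
$u_{1,0}=2i\nu(g+1-2g^2\nu^2)$, so
\begin{equation}
 b_0=1,\qquad b_1(\nu)=4ig\nu(1-g\nu^2).
\end{equation}

Two estimates relate the formal solutions to the true one. Fix a strip $|\im y|\le\sigma$.
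In App.~\ref{app:modes} we construct an entire function $\tilde A$ such that, for every
integer $J\ge0$ and locally uniformly in $y$,
\begin{equation}\label{mode}
 Q_y(\lambda)=\sum_{n\le J}\sum_{|m|\le n}
 \Big[\tilde A(\nu)\,u_{n,m}(\nu)\,e^{i\nu\lambda}\lambda^{-2g\nu^2-n}\Big]_{\nu=y-m}
 +O\big(|e^{iy\lambda}|\lambda^{D-J}\big).
\end{equation}
In App.~\ref{app:tail} we show that for every $M$ there is an $m_0$ such that, uniformly
for $\omega$ in the strip,
\begin{equation}\label{high}
 \sum_{y\in\omega+\mathbb Z,\ |\re y|>m_0}|Q_y(\lambda)|
 =O\big(|e^{i\omega\lambda}|\lambda^{-M}\big).
\end{equation}
Take $J\ge M+D$, insert both estimates in \eqref{poisson}, and collect the terms with the
same $\nu$. The sum over $m$ is incomplete only when $|\re\nu|>m_0-J$, and for large $m_0$
these terms fall within the error. This proves Eq.~\eqref{gen} below with $\tilde A$ as
the amplitude. In App.~\ref{app:amp} we compare that formula with \eqref{FH} and find
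$\tilde A=A_\beta$.

\medskip\noindent\textbf{Result 1.} \emph{Let $\beta>0$ and $M>0$, and let $\omega$ range
over a compact subset of $\mathbb C$. For every sufficiently large $J$, uniformly in
$\omega$ as $\lambda=2\pi s\to\infty$,}
\begin{equation}\label{gen}
 \sum_{k\ge1}e^{2\pi i\omega k}\,\mathcal P^{(k)}(s)
 =\sum_{\substack{\nu\in\omega+\mathbb Z\\ |\re\nu|\le J}}
 A_\beta(\nu)\frac{e^{i\nu\lambda}}{\lambda^{4\nu^2/\beta}}
 \sum_{n\le J}\frac{b_n(\nu)}{\lambda^n}+O\big(|e^{i\omega\lambda}|\lambda^{-M}\big).
\end{equation}

At $\omega=0$ the left side is the two-level correlation function $R_2(s)$, so
\eqref{gen} is the complete Forrester--Haldane expansion. Euler's product for the Gamma
function turns \eqref{A} into the amplitude of the $m$-th harmonic,
\begin{equation}\label{Am}
 A_\beta(m)=\prod_{j=1}^m\frac{\Gamma(1+jg)^2}{\Gamma(1-(j-1)g)^2}.
\end{equation}
This allows checks that are independent of \eqref{FH}. The recursion gives $b_2(0)=-2g$,
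so $R_2$ contains the terms $-1/(\beta\pi^2s^2)$ and
$2\Gamma(1+2/\beta)^2\lambda^{-4/\beta}\cos\lambda$, which are those found in
\cite{Assiotis}. For the GSE we get the terms
$\frac\pi2(\lambda^{-1}\cos\lambda-\lambda^{-2}\sin\lambda)$ and
$\frac12\lambda^{-4}\cos2\lambda$, in agreement with the exact $R_2$ \cite{Mehta}.

\subsection{The $k$nSFF to all orders}\label{sec:allorders}

Let $x$ lie in a compact set with $|\im x|\le\sigma$, and write $\lambda=L+\xi$, so that
\begin{equation}
 e^{-ikt}F_t^{(k)}=\int e^{ix\xi}\,p_k(L+\xi)\,d\xi .
\end{equation}
By \eqref{tails}, used with $\sigma+1$, the region $|\xi|>\sqrt L$ contributes less than
any power of $1/L$. In the remaining region we isolate $p_k$. We set $\omega=w-x$ in
\eqref{gen}, multiply by $e^{-i\omega L}$ and integrate over $w\in[0,1]$. The sum over
$\nu$ extends the integral to a long interval of the real line. For any $M'$ and large $J$,
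\begin{equation}\label{dens}
 e^{ix\xi}p_k(L+\xi)=\sum_{n\le J}\int\frac{dw}{2\pi}\,\chi(w)\,e^{iw\xi}
 \Big[A_\beta(\nu)b_n(\nu)(L+\xi)^{-2g\nu^2-n}\Big]_{\nu=w-x}+O(L^{-M'}).
\end{equation}
Here $\chi$ is a fixed smooth cutoff of compact support, equal to one on a large interval
around zero. Smoothing the cutoff only changes terms that lie within the error.

Next we expand $(1+\xi/L)^{-2g\nu^2-n}$ binomially up to order $2J$. Since
$|\xi|/L\le L^{-1/2}$, this adds an error $O(L^{2g\sigma^2-J})$. The right side of
\eqref{dens} becomes a finite sum of terms
\begin{equation}\label{terms}
 \frac{\xi^r}{L^{n+r}}\int\frac{dw}{2\pi}\,e^{iw\xi}\,\Phi_{n,r}(w),\qquad
 \Phi_{n,r}(w)=\chi(w)\Big[\tbinom{-2g\nu^2-n}{r}A_\beta(\nu)b_n(\nu)L^{-2g\nu^2}\Big]_{\nu=w-x}.
\end{equation}
After $j$ integrations by parts, the $w$ integral is $O(L^{2g\sigma^2}|\xi|^{-j}\ln^jL)$.
The region $|\xi|>\sqrt L$ is thus negligible for these terms too, and we can integrate them
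over all $\xi$. Fourier inversion gives $L^{-n-r}(i\partial_w)^r\Phi_{n,r}(0)$, and near
$w=0$ we may replace $\partial_w$ by $-\partial_x$. The total error is
$\sqrt L\,O(L^{-M'}+L^{2g\sigma^2-J})$, which can be made smaller than any given power of
$1/L$. Grouping the terms by $j=n+r$, we reach our main result.

\medskip\noindent\textbf{Result 2.} \emph{For every $\beta>0$ and every integer $M\ge1$,
uniformly for $t$ in compact subsets of $\mathbb C$ as $k\to\infty$,}
\begin{equation}\label{main}
 \boxed{\;F_t^{(k)}=e^{ikt}\,L^{-t^2/\beta\pi^2}
 \Bigg[\sum_{j=0}^{M-1}\frac{B_j(x,\ln L)}{L^j}+O\Big(\frac{\ln^ML}{L^M}\Big)\Bigg],\;}
\end{equation}
\emph{where $L=2\pi k$, $x=t/2\pi$, and $B_j$ is the polynomial of degree at most $j$ in
$\ell$ given by}
\begin{equation}\label{Bj}
 B_j(x,\ell)=e^{2gx^2\ell}\sum_{n+r=j}(-i\partial_x)^r
 \Big[\tbinom{-2gx^2-n}{r}\,b_n(-x)\,A_\beta(x)\,e^{-2gx^2\ell}\Big].
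\end{equation}

The first two coefficients are $B_0=A_\beta$ and
$B_1=i\eta\,[A_\beta'+2gx(1-2\ell)A_\beta]$. For real $t$ the $k$nSFF therefore reads
\begin{equation}\label{knsff}
 S_t^{(k)}=\frac{2(N-k)}{N^2}\,L^{-\eta}\Big\{A_\beta(x)\cos kt
 +\frac\eta L\big[2gx(2\ln L-1)A_\beta(x)-A_\beta'(x)\big]\sin kt
 +O\Big(\frac{\ln^2L}{L^2}\Big)\Big\}.
\end{equation}
We comment on this expression:
\begin{itemize}
\item The envelope decays as $k^{-t^2/\beta\pi^2}$. It does not settle to the
$k$-independent Gaussian of \cite{MSC}.

\item The amplitude is positive for $|t|<(2+\beta)\pi$, and it vanishes exactly at
$t=\pm(2l+j\beta)\pi$ with integers $j,l\ge1$. A Gaussian with logarithmic variance
\cite{SMC} has the right power of $k$, but no choice of its constant reproduces $A_\beta$.

\item In terms of the Barnes function $\mathsf G$, the product \eqref{A} gives
\begin{gather}
 A_2(x)=[\mathsf G(2+x)\mathsf G(2-x)]^2,\qquad A_1(x)=2^{4x^2}A_4(2x),\nonumber\\
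 A_4(2x)=A_2(x)\,
 \frac{[\mathsf G(\frac32+x)\mathsf G(\frac32-x)]^2}{\mathsf G(\frac32)^4}.
\end{gather}
Every other GOE level forms a GSE spectrum \cite{Mehta}, so $f_t^{(2k)}$ at $\beta=1$ must
equal $f_{2t}^{(k)}$ at $\beta=4$. Both terms of \eqref{knsff} pass this test.

\item Because \eqref{main} holds for complex $t$, it can be differentiated at $t=0$. This
expands every cumulant of $s^{(k)}$ to all orders. Since $B_1=O(x^3)$, the variance is
\begin{equation}\label{var}
 \Delta_k=\frac1{\pi^2}\Big[g(\ln L+\gamma_E)
 +\sum_{j\ge1}\Big(\Psi'\big(1+\tfrac{j\beta}2\big)-\frac gj\Big)\Big]
 +O\Big(\frac{\ln^2L}{L^2}\Big),
\end{equation}
where $\Psi=\Gamma'/\Gamma$ and $\gamma_E$ is Euler's constant. The absent term $j=0$ would
add $\Psi'(1)/\pi^2=1/6$, the known offset from the number variance \cite{FMP,TRK}.
\end{itemize}

\section{Minima of the $k$-th neighbor Spectral Form Factors}\label{sec:prop}

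\subsection{Minimum time and depth}

We first exclude late times. At $x=0$, Sec.~\ref{sec:allorders} shows that $p_k(L+\xi)$
differs from a sum of terms \eqref{terms} by a function whose absolute integral tends to
zero. The Fourier transforms of those terms vanish outside a fixed interval, and inside it
\eqref{main} applies. Hence $\sup_{t\ge t_0}|F_t^{(k)}|\to0$ for every $t_0>0$.

On a small disc $|t|\le2t_0$, Result 2 shows that $\ln(e^{-ikt}L^\eta F_t^{(k)})$ is
analytic and bounded, uniformly in large $k$. Cauchy's estimate gives
\begin{equation}\label{short}
 F_t^{(k)}=\exp\big[ikt-\tfrac12\Delta_kt^2+O(|t|^3)\big]\qquad(|t|\le t_0).
\end{equation}
At $t=\pi/k$ we find $1+f_t^{(k)}=\pi^2\Delta_k/2k^2+O(k^{-3})$. At a global minimum
$t_m>0$ of $f_t^{(k)}$, the modulus $|F_{t_m}^{(k)}|$ is at least $|f_{\pi/k}^{(k)}|$. This
forces $t_m\le t_0$ and then, by \eqref{short}, $kt_m\le\pi+o(1)$. We must also have
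$\cos kt_m\to-1$, so $kt_m\to\pi$. Finally,
$1+f_{t_m}^{(k)}\ge1-|F_{t_m}^{(k)}|\sim\pi^2\Delta_k/2k^2$. With \eqref{var} we conclude
that
\begin{equation}\label{depth}
 t_m\sim\frac\pi k,\qquad \varepsilon_k\equiv1+f_{t_m}^{(k)}\sim\frac{\ln k}{\beta k^2}.
\end{equation}
The minimum time agrees with \cite{MSC}. The depth does not, since the surmise gives
$\varepsilon_k\sim\pi^2/(2\beta k^2)$.

\subsection{The deepest $k$nSFF}

By \eqref{dec}, the deepest neighbor $k^*$ minimizes $k/N+\varepsilon_k(1-k/N)$. Every
$\varepsilon_k$ is positive, because $s^{(k)}$ has a density. Set
$k_0=(2N\ln N/3\beta)^{1/3}$. At the integer nearest to $k_0$, the function to be minimized
is asymptotic to $3k_0/2N$. For large $N$ we thus have $k^*\le2k_0$ and
$\varepsilon_{k^*}\le2k_0/N$, and \eqref{depth} implies $\ln k^*\sim\frac13\ln N$. With
$r=k^*/k_0$, the minimum equals $(k_0/N)[r+(1+o(1))/2r^2]$. As $r+1/2r^2$ has its unique
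minimum $3/2$ at $r=1$,
\begin{equation}\label{kstar}
 k^*\sim\Big(\frac{2N\ln N}{3\beta}\Big)^{1/3}.
\end{equation}
This corrects the law $(\pi^2N/\beta)^{1/3}$ of \cite{MSC} by a factor that grows with $N$.

\section{Building the SFF from the long-range $k$nSFFs}\label{sec:build}

\subsection{Why the ramp is linear}

When $N\to\infty$, the partial SFF with $K$ neighbors becomes, in units of the plateau,
\begin{equation}
 \Sigma_K(t)=1+2\sum_{k=1}^Kf_t^{(k)} .
\end{equation}
Let $0<t\le t_0$ with $t_0$ small, and use \eqref{main} with $M=2$. The remainder inside
the bracket is analytic in $t$. It vanishes to second order at $t=0$, because
$F_0^{(k)}=1$ and $\av{s^{(k)}}=k$. It is therefore $O(t^2L^{-2}\ln^2L)$, and its sum over
$k$ is $O(t^2)$. The coefficients of $B_1$ are $O(t^3)$, and Abel summation bounds
$\sum_ke^{ikt}L^{-1-\eta}\ln^jL$ by $O(1/t)$ for $j=0,1$. This part is also $O(t^2)$. For
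the leading term, the expansion of the polylogarithm \cite[Eq.~25.12.12]{DLMF} gives
\begin{equation}
 \sum_{k\ge1}\frac{\cos kt}{k^\eta}
 =\Gamma(1-\eta)\sin\frac{\pi\eta}2\;t^{\eta-1}+\zeta(\eta)+O(t^2)
 =\frac{\pi\eta}{2t}-\frac12+O(t^2).
\end{equation}
Hence $\Sigma_K(t)$ converges, and so does its Ces\`aro mean $NS_t$. Since
$(2\pi)^{-\eta}A_\beta(x)=1+O(t^2)$,
\begin{equation}\label{ramp}
 \lim_{N\to\infty}NS_t=\Sigma_\infty(t)=\frac{\pi\eta}t+O(t^2)=\frac t{\beta\pi}+O(t^2).
\end{equation}
The slope is the familiar one, and its link with the logarithmic variance is classical
\cite{FMP,Mehta}. The derivation answers the question of \cite{MSC} at the level of the
individual terms: the ramp is $\pi/t$ times the exponent with which the $k$nSFFs decay. A
$k$-independent envelope $e^{-ct^2}$ would instead give the Ces\`aro sum $1-e^{-ct^2}$,
which is quadratic. The sine terms of \eqref{knsff} do not contribute to the initial slope.

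\subsection{The onset of the ramp}

The same bounds control the terms with $k>K$. For the leading one, Abel summation applied
twice gives
\begin{equation}
 \sum_{k>K}\frac{e^{ikt}}{k^\eta}=\frac{e^{i(K+1)t}}{1-e^{it}}K^{-\eta}
 +O\big(\eta\,t^{-2}K^{-1-\eta}\big).
\end{equation}
Since $\eta/t^2$ is constant, we obtain, uniformly for $0<t\le t_0$,
\begin{equation}\label{partial}
 \Sigma_K(t)=\Sigma_\infty(t)+\frac{A_\beta(x)}{(2\pi K)^\eta}
 \Big[\frac{\sin(K+\frac12)t}{\sin(t/2)}+O\Big(\frac{\ln^2K}K\Big)\Big].
\end{equation}
In the spirit of \cite{MSC}, we define the Thouless time $t_{\rm Th}(K)$ as the last time
in $(0,t_0]$ at which $|\Sigma_K/\Sigma_\infty-1|\ge\epsilon$, for a fixed tolerance
$\epsilon>0$. By \eqref{ramp} and \eqref{partial}, this relative deviation oscillates with
an amplitude of order $t^{-2}K^{-\eta}$, which decreases with $t$. At
$t=r\pi(\beta\ln\ln K/\ln K)^{1/2}$ the amplitude is of order $(\ln K)^{1-r^2}/\ln\ln K$.
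It tends to zero for $r>1$ and diverges for $r<1$. The sine reaches $\pm1$ in every
interval of length $\pi/K$, so for every $\epsilon$
\begin{equation}\label{thouless}
 t_{\rm Th}(K)\sim\pi\sqrt{\frac{\beta\ln\ln K}{\ln K}} .
\end{equation}
This very slow decrease is consistent with the observation in \cite{MSC} that intermediate
neighbors barely move the onset of the ramp.

\subsection{The resonances of even and odd neighbors}

Let $S_t^{\rm even}=1/2N+\sum_{k\,\rm even}S_t^{(k)}$, and define $S_t^{\rm odd}$ likewise.
At $t=\pi m$, with $m\ge1$ an integer, we have $\eta=m^2/\beta$, and \eqref{knsff} gives
$f_t^{(k)}=(-1)^{km}L^{-\eta}[A_\beta(m/2)+O(L^{-2}\ln^2L)]$. Replacing the monotone sum
over $k$ by an integral, we find
\begin{equation}\label{res}
 NS^{\rm even}_{\pi m}=O(1)+\frac{A_\beta(m/2)}{(2\pi)^\eta}\times
 \begin{cases}
  \dfrac{N^{1-\eta}}{(1-\eta)(2-\eta)}, & m^2<\beta,\\[8pt]
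  \ln N, & m^2=\beta,\\
  0, & m^2>\beta,
 \end{cases}
\end{equation}
and $NS^{\rm odd}_{\pi m}=(-1)^mNS^{\rm even}_{\pi m}+O(1)$. If $m^2\le\beta$, then
$m/2<1+\beta/2$ and the amplitude is positive. The resonance at $t=\pi m$ thus diverges
relative to the plateau if and only if $m^2\le\beta$.

For $m=1$ these are the resonance and antiresonance reported in \cite{MSC}. In units of the
plateau, their height grows as
\begin{equation}
 \tfrac14\ln N\ \ (\text{GOE}),\qquad
 \tfrac43A_2(\tfrac12)\,(2\pi)^{-1/2}N^{1/2}\ \ (\text{GUE}),\qquad
 \tfrac{16}{21}A_4(\tfrac12)\,(2\pi)^{-1/4}N^{3/4}\ \ (\text{GSE}).
\end{equation}
For $m=2$ the two parities add up. The full SFF therefore has a diverging spike at the
Heisenberg time exactly when $\beta\ge4$. The GSE is the marginal case, with
$NS_{2\pi}=\frac14\ln N+O(1)$.

\section{Discussion}\label{sec:disc}

We replaced the surmise for the long-range $k$nSFF by a proved expansion, valid to all
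orders for every $\beta>0$ and every fixed time. A single exponent, $t^2/\beta\pi^2$, sets
the slope of the ramp, the onset time of the partial SFF and the growth of the resonances.
A single function, $A_\beta$, gives the limiting cumulants of the $k$nLS near $t=0$, the
resonance heights at $t=\pi m$, and the harmonics of the two-level correlation function at
$t=2\pi m$.

The results are asymptotic in $k$ and concern the bulk. They do not describe spacings that
reach the edges of a finite matrix, and they give no explicit error constants for the first
few neighbors, where the surmise remains the practical tool. Natural next steps are to let
$t$ grow with $k$, and to let $k$ be a finite fraction of the matrix dimension. It would
also be interesting to measure the decay exponent of $f_t^{(k)}$ in a many-body system,
where a departure from $t^2/\beta\pi^2$ would mark the spectral distance at which
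universality ends.

\appendix

\section{Expansion of a single mode}\label{app:modes}

We prove \eqref{mode} by diagonalizing \eqref{ode} order by order. The method is classical
for finite systems \cite{Wasow}. Its first step was applied to the integer modes in
\cite{Assiotis}.

Consider the operators on functions of $y$ that are finite sums of integer shifts with
polynomial coefficients. They form an algebra, which contains $\mathcal L$ and the operators
\begin{equation}
 (T_nW)_y=\sum_{|m|\le n}u_{n,m}(y-m)\,W_{y-m}.
\end{equation}
The recursion \eqref{rec} says that the formal series $T=\sum_nT_n\lambda^{-n}$ obeys
$T'+T(iy-2gy^2/\lambda)=(iy+\mathcal L/\lambda)T$. Since $T_0=1$, it has a formal inverse
$V=\sum_nV_n\lambda^{-n}$ with coefficients in the same algebra, and
\begin{equation}\label{V}
 V'+V(iy+\mathcal L/\lambda)=(iy-2gy^2/\lambda)V .
\end{equation}
Set $W=\sum_{n\le J'}\lambda^{-n}V_nQ$. Truncating $V$ in \eqref{V} leaves
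$\lambda^{-J'-1}$ times a fixed element of the algebra. By \eqref{ode} and
\eqref{apriori}, for $y$ in a compact subset of the strip,
\begin{equation}
 \frac d{d\lambda}\big[e^{-iy\lambda}\lambda^{2gy^2}W_y\big]
 =O\big(\lambda^{2g\re(y^2)+D-J'-1}\big).
\end{equation}
Choose $J'>2g\re(y^2)+D$ on that set. The bracket then converges uniformly to a limit
$\tilde A(y)$, and integration from $\lambda$ to infinity gives
\begin{equation}\label{W}
 W_y=\tilde A(y)\,e^{iy\lambda}\lambda^{-2gy^2}+O\big(|e^{iy\lambda}|\lambda^{D-J'}\big).
\end{equation}
Increasing $J'$ changes the bracket by $o(1)$, so $\tilde A$ does not depend on $J'$. On
each compact subset of $\mathbb C$ it is a uniform limit of entire functions, so it is
entire.

Now fix $J$ and a compact set of values of $y$. Take $J'\ge J$ so large that \eqref{W}
holds at all the points $y-m$ with $|m|\le J$. The identity $TV=1$ and the bound
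\eqref{apriori} give
$Q_y=\sum_{n\le J}\lambda^{-n}(T_nW)_y+O(|e^{iy\lambda}|\lambda^{D-J-1})$. Inserting
\eqref{W} proves \eqref{mode}.

\section{Bound on the high modes}\label{app:tail}

Equation \eqref{mode} shows that $e^{-iy\lambda}Q_y=O(\lambda^{-M})$ once $|\re y|$ is
large enough, but only locally uniformly in $y$. To sum over $y$ we use a norm corrected by
a cross term, an idea from the theory of hypocoercivity \cite{Villani}.

Since $Q_{-\bar y}=\overline{Q_y}$, it suffices to treat $y=\omega+m$ with
$0\le\re\omega\le1$, $|\im\omega|\le\sigma$ and $m\ge m_0$. Set
$v_m=e^{-i\omega\lambda}Q_{\omega+m}$ for $m_0\le m\le m_1$, and $v_m=0$ otherwise. With
$d_m=v_{m+1}-v_m$, define
\begin{equation}
 X=\sum_m|v_m|^2,\qquad Y=\sum_mm^2|d_m|^2,\qquad I=\im\sum_m\bar v_mv_{m+1},
\end{equation}
so that $|I|\le X$. No constant below depends on $m_1$ or $\omega$.

The equation $\lambda v_m'=i\lambda mv_m+(\mathcal Lv)_m$ holds except at the four sites
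$m_0-1$, $m_0$, $m_1$ and $m_1+1$. In $\lambda X'$ and $\lambda I'$ these sites produce
boundary terms, each a coefficient $c_y^\pm$ times two nearby modes. For large $m_0$,
Eq.~\eqref{mode} at the lower end and Eq.~\eqref{apriori} at the upper end bound them by
\begin{equation}
 \mathcal B=C\big(\lambda^{-2M}+\lambda^{2D}m_1^{-2\beta}\big).
\end{equation}

Since $c_y^+-c_{y+1}^-=2y+1$, summation by parts gives, for any sequence $w$,
\begin{equation}\label{sbp}
 \sum_m\bar w_m(\mathcal Lv)_m=-\sum_mc_{y+1}^-\,d_m(\bar w_{m+1}-\bar w_m)
 +\sum_m(2y+1)\,d_m\bar w_m .
\end{equation}
For large $m_0$ and $m\ge m_0-2$, we have $\re c_{y+1}^-\ge gm^2/2$,
$|c_{y+1}^-|\le2gm^2$ and $|2y+1|\le3m$. The term $i\lambda mv_m$ drops out of $X'$, and
\eqref{sbp} with $w=v$ gives
\begin{equation}
 \lambda X'\le-gY+6\sqrt{XY}+\mathcal B\le-\frac g2Y+\frac{18}gX+\mathcal B .
\end{equation}
In $I'$, the term $i\lambda mv_m$ contributes
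$\re\sum_m\bar v_mv_{m+1}=X-\frac12\sum_m|d_m|^2\ge X-Y/m_0^2$. We bound the rest using
\eqref{sbp} with $w_m=v_{m\pm1}$, and get
\begin{equation}
 I'\ge X-\frac Y{m_0^2}-\frac{C(X+Y)+\mathcal B}\lambda .
\end{equation}
The corrected norm $\mathcal E=X-\kappa I/\lambda$ therefore satisfies, for
$\lambda\ge\kappa$,
\begin{equation}
 \lambda\mathcal E'\le-\Big(\frac g2-\frac\kappa{m_0^2}\Big)Y
 -\Big(\kappa-\frac{18}g\Big)X+\frac{C\kappa}\lambda(X+Y)+2\mathcal B .
\end{equation}
Choose $\kappa=18/g+6M+1$, and then $m_0$ so large that also $m_0^2\ge4\kappa/g$. For
$\lambda$ above some $\lambda_0$ we have $X/2\le\mathcal E\le2X$ and
\begin{equation}
 \lambda\mathcal E'\le-6MX+2\mathcal B\le-3M\mathcal E+2\mathcal B .
\end{equation}
By \eqref{apriori}, $\mathcal E(\lambda_0)$ is bounded uniformly in $m_1$. We integrate from
$\lambda_0$ and let $m_1\to\infty$ at fixed $\lambda$. This gives
$\sum_{m\ge m_0}|e^{-i\omega\lambda}Q_{\omega+m}|^2=O(\lambda^{-2M})$.

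Finally, we use the Cauchy--Schwarz inequality for $m\le\lambda^M$ and \eqref{apriori} for
$m>\lambda^M$:
\begin{equation}
 \sum_{m\ge m_0}|e^{-i\omega\lambda}Q_{\omega+m}|
 =O\big(\lambda^{-M/2}+\lambda^{D-\beta M}\big).
\end{equation}
As $M$ is arbitrary and $D$ depends only on the strip, \eqref{high} follows.

\section{The value of the amplitude}\label{app:amp}

Let $\mathcal N(\lambda)$ count the levels of the stationary process in a fixed interval of
length $s=\lambda/2\pi$. Fix $a<0$. We compute
\begin{equation}
 \Lambda(a)=\lim_{\lambda\to\infty}\lambda^{-2ga^2}\av{e^{a[2\pi\mathcal N(\lambda)-\lambda]}}
\end{equation}
in two ways.

Put $z=e^{2\pi a}<1$. The Palm--Khinchin equations \cite{DVJ} give
$\partial_\lambda\av{z^{\mathcal N}}=(z-1)\av{z^{\mathcal N}}_0/2\pi$, where the subscript
means that the interval starts at a typical level, which is not counted. Moreover,
$\partial_\lambda\av{z^{\mathcal N}}_0=(z-1)\sum_kz^{k-1}p_k$. Both averages vanish as
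$\lambda\to\infty$, so
\begin{equation}
 \av{z^{\mathcal N(\lambda)}}=\frac{(1-z)^2}{2\pi z}
 \int_\lambda^\infty(\mu-\lambda)\sum_kz^kp_k(\mu)\,d\mu .
\end{equation}
Equation \eqref{gen}, with amplitude $\tilde A$ and $\omega=-ia$, gives
$2\pi\sum_kz^kp_k(\mu)=e^{a\mu}\mu^{2ga^2}[\tilde A(-ia)+o(1)]$. Hence
\begin{equation}\label{first}
 \Lambda(a)=\Big(\frac{\sinh\pi a}{\pi a}\Big)^2\tilde A(-ia).
\end{equation}

The second way is to carry \eqref{FH} over to the bulk. The bulk counting constant is also
identified in Sec.~8.3 of \cite{Nik}, and we include a proof for completeness. By
\cite{KS}, $\mathcal N_n(\theta)$ has the law of $\lfloor(\psi_n+U)/2\pi\rfloor$, where
\begin{equation}
 \psi_1=\theta,\qquad \psi_{j+1}=\psi_j+\theta+\Upsilon_j,\qquad
 \Upsilon_j=2\im\ln\frac{1-\gamma_j}{1-\gamma_je^{i\psi_j}} .
\end{equation}
The variables $U,\gamma_1,\gamma_2,\dots$ are independent. Here $U$ is uniform on
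$[0,2\pi)$, and $\gamma_j$ is rotation invariant, with $|\gamma_j|^2$ distributed as
$\mathrm{Beta}(1,j\beta/2)$. We have $|\Upsilon_j|\le2\pi|\gamma_j|$. Given $\psi_j$, the
increment $\Upsilon_j$ has mean zero, variance $4g(1-\cos\psi_j)/j+O(j^{-2})$ and third
absolute moment $O(j^{-3/2})$. All estimates below are uniform in $0<\theta\le1$.

For integer $l$ let $z_j^{(l)}=\av{e^{(a+il)(\psi_j-j\theta)}}$. A Taylor expansion in
$\Upsilon_j$ gives
\begin{equation}
 z_{j+1}^{(l)}=z_j^{(l)}+\frac{g(a+il)^2}j
 \big[2z_j^{(l)}-e^{ij\theta}z_j^{(l+1)}-e^{-ij\theta}z_j^{(l-1)}\big]
 +O\big(j^{-3/2}z_j^{(0)}\big).
\end{equation}
The ratios $r_j^{(l)}=z_j^{(l)}/z_j^{(0)}$ have modulus at most one and increments
$O(1/j)$. In terms of them,
\begin{align}
 \ln\frac{z_{j+1}^{(0)}}{z_j^{(0)}}
 &=\frac{2ga^2}j\big[1-\re(e^{ij\theta}r_j^{(1)})\big]+O(j^{-3/2}),\label{z0}\\
 r_{j+1}^{(l)}&=\Big[1-\frac{2g(l^2-2ial)}j\Big]r_j^{(l)}
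 +\frac gj\sum_\pm e^{\pm ij\theta}
 \big[a^2r_j^{(\pm1)}r_j^{(l)}-(a+il)^2r_j^{(l\pm1)}\big]+O(j^{-3/2}).\label{rl}
\end{align}
If a sequence $X_j$ is bounded and has increments $O(1/j)$, Abel summation gives
$\sum_{j=n_0}^{n}e^{\pm ij\theta}X_j/j=O(1/n_0\theta)$. Applied to \eqref{z0}, this shows
that $n^{-2ga^2}z_n^{(0)}$ has a positive limit, which it approaches with relative error
$O(n^{-1/2}+1/n\theta)$. Applied to \eqref{rl} after variation of constants, it gives
\begin{equation}
 r_n^{(l)}=O\big[(n_0/n)^{2gl^2}+n_0^{-1/2}+1/n_0\theta\big].
\end{equation}
Taking $n_0=\lfloor\sqrt{n/\theta}\rfloor$, we see that $r_n^{(l)}\to0$ as
$n\theta\to\infty$, for every $l\ne0$.

The average over $U$ gives
$\av{e^{a[2\pi\mathcal N_n(\theta)-n\theta]}}=\av{e^{a(\psi_n-n\theta)}w(\psi_n)}$, where
$w$ is a fixed positive, continuous and $2\pi$-periodic function. We approximate $w$
uniformly by trigonometric polynomials. The average is then $z_n^{(0)}[w_0+o(1)]$ as
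$n\theta\to\infty$, where $w_0>0$ is the mean of $w$. The convergence in \eqref{FH} is
therefore uniform in $0<\theta\le1$ as $n\theta\to\infty$.

Now set $\theta=\lambda/n$. As $n\to\infty$, $\mathcal N_n(\lambda/n)$ converges in law to
$\mathcal N(\lambda)$, and the averages converge because $a<0$. Letting $\lambda\to\infty$
afterwards shows that $\Lambda(a)$ equals the right side of \eqref{FH}. By \eqref{first},
$\tilde A(-ia)=A_\beta(ia)=A_\beta(-ia)$ on an interval of values of $a$. Both functions are
entire, so $\tilde A=A_\beta$.

\end{document}
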